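\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HM}{\widehat{HM}}
\newcommand{\s}{\mathfrak s}

\begin{document}

\title{Polyhedral Lagrangian embeddings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polyhedral Lagrangian in $\R^{2n}$ is a piecewise linear $n$-dimensional submanifold whose faces lie in Lagrangian planes. We determine which closed manifolds occur: a closed, connected PL $n$-manifold has a polyhedral Lagrangian embedding in $\R^{2n}$ if and only if it is neither $S^2$ nor $\RP^2$. For $n\geq 3$ the embedding can be taken to be exact, with no hypothesis on the tangent bundle or on smoothability. To construct it, we obtain an immersion from a coloring of a triangulation, gather the double points in one face, and absorb them into a conical point. To exclude the two exceptions, we enclose the polyhedron in a Liouville domain and apply Seiberg--Witten theory.
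\end{abstract}

\maketitle

\section{Introduction}

A basic problem in symplectic topology is to decide which closed $n$-manifolds embed as Lagrangian submanifolds of $\R^{2n}$. For surfaces the answer is known: they are the torus and the non-orientable surfaces whose Euler characteristic is a negative multiple of $4$ \cite{Giv,Aud,She,Nem}. In all dimensions there are both soft and hard obstructions. The complexified tangent bundle must be trivial, and by Gromov's theorem \cite{Gro} the embedding is never exact, so the first Betti number must be positive.

The same problem can be posed for \emph{polyhedral} Lagrangians, which are assembled from flat Lagrangian simplices; see Definition~\ref{defn:poly}. Much less is known about these. Jauberteau, Rollin and Tapie \cite{JRT} and Rollin \cite{Rol} approximate smooth tori by polyhedral isotropic and Lagrangian tori. In the opposite direction, Abouzaid \cite[Question 8]{FP} shows that a polyhedral Lagrangian surface with four faces at each vertex can be smoothed. For piecewise linear symplectic structures, see Bertelson and Distexhe \cite{BD}.

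Lagrangians with isolated singularities give some indication of what to expect. Givental \cite{Giv} and Nemirovski and Siegel \cite{NS} determined which surfaces embed in $\R^4$ as Lagrangians with open Whitney umbrellas. For $n\geq 3$, Eliashberg and Murphy \cite{EM} embedded a smooth manifold $M$ with a single conical point, provided that $T(M\setminus pt)\otimes\C$ is trivial. A polyhedron, however, must be flat on its faces, may be singular along strata of every dimension, and may be knotted at its vertices. In this paper we ask which closed manifolds admit a polyhedral Lagrangian embedding. To our knowledge this has not been determined in any dimension $n\geq 2$. It turns out that there are exactly two exceptions.

\begin{theorem}\label{thm:main}
A closed, connected PL manifold $M$ of dimension $n\geq1$ admits a polyhedral Lagrangian embedding in $\R^{2n}$ if and only if $M$ is neither $S^2$ nor $\RP^2$.
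\end{theorem}

For $n=1$ any polygon will do. The other cases are Theorems~\ref{thm:high}, \ref{thm:obs} and~\ref{thm:surf} below.

\subsection{Embeddings in dimension at least three}
In these dimensions neither the soft nor the hard obstructions survive.

\begin{theorem}\label{thm:high}
Every closed, connected PL manifold of dimension $n\geq 3$ admits an exact polyhedral Lagrangian embedding in $\R^{2n}$.
\end{theorem}

\begin{corollary}\label{cor:ex}
In every dimension $n\geq3$, spheres, real projective spaces and closed hyperbolic manifolds are exact polyhedral Lagrangians in $\R^{2n}$. So are the complex projective spaces of real dimension at least $4$, and all closed PL manifolds that have no smooth structure.
\end{corollary}

\begin{remark}
For $m\geq3$, the first Pontryagin class of $\mathbb{CP}^m\setminus pt$ is non-zero. Thus $\mathbb{CP}^m$ has no Lagrangian immersion in $\R^{4m}$ even if one singular point is allowed, and the conical embeddings of \cite{EM} do not reach it. We use the $h$-principle of \cite{EM} only inside a single face. The topology of $M$ is carried by a combinatorial immersion, Proposition~\ref{prop:imm}, which needs no tangential data.
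\end{remark}

\subsection{Obstructions to polyhedral Lagrangian surfaces}
In view of Theorem~\ref{thm:high}, the next result is special to dimension four.

\begin{theorem}\label{thm:obs}
Neither $S^2$ nor $\RP^2$ admits a polyhedral Lagrangian embedding in $\R^4$.
\end{theorem}

The corresponding statement for surfaces with open Whitney umbrellas is contained in \cite{NS}. There the links of the singular points are unknotted, whereas here they are arbitrary. We modify the Liouville form so that the whole polyhedron lies behind the concave end of an exact symplectic cobordism. Modifications of this kind are used in \cite{Cha} and \cite[Theorem 1.1]{CLLMPT} to turn double points into negative ends. Floer theory was applied to contact type hypersurfaces in $\R^4$ by Mark and Tosun \cite{MT}.

\subsection{Examples of polyhedral Lagrangian surfaces}
All the remaining surfaces have explicit models.

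\begin{theorem}\label{thm:surf}
Every closed, connected surface other than $S^2$ and $\RP^2$ admits a polyhedral Lagrangian embedding in $\R^4$.
\end{theorem}

\begin{remark}
This includes the Klein bottle and the orientable surfaces of genus at least $2$, which have no smooth Lagrangian embedding. Hence the smoothing theorem of \cite{FP} fails if its hypothesis on the vertices is dropped. The surfaces that we construct are not exact, and we do not decide which surfaces have exact polyhedral embeddings.
\end{remark}

\medskip
\noindent\textbf{Outline:} Section~\ref{sec:bg} fixes definitions and states the results on approximation and on Lagrangian caps that we need. In Section~\ref{sec:imm} we construct immersions and move their double points. Theorem~\ref{thm:high} is proved in Section~\ref{sec:high}, Theorem~\ref{thm:obs} in Section~\ref{sec:obs}, and Theorem~\ref{thm:surf} in Section~\ref{sec:ex}. The approximation result is proved in Appendix~\ref{app}.

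\section{Polyhedral Lagrangians and conical points}\label{sec:bg}

The first subsection concerns polyhedral maps and how they approximate smooth ones. The second concerns smooth Lagrangians with a conical point.

\subsection{Polyhedral isotropic maps}
We identify $\R^{2n}$ with $\C^n$, and write $\omega=\sum dx_j\wedge dy_j$ and $\lambda_0=\frac12\omega(z,dz)$.

\begin{definition}\label{defn:poly}
Let $P$ be a compact polyhedron. A map $f:P\to\C^n$ is \textbf{polyhedral isotropic} if $P$ has a triangulation on each simplex of which $f$ is affine and $f^*\omega=0$. It is \textbf{exact} if $f^*\lambda_0$ integrates to zero over every PL loop. If $P$ is an $n$-manifold and $f$ is injective, then $f$ is a \textbf{polyhedral Lagrangian embedding}.
\end{definition}

\begin{remark}\label{rem:prim}
On an isotropic simplex with a vertex $z_0$, we have $\lambda_0=\frac12\omega(z_0,dz)$. So $f^*\lambda_0$ is constant on each simplex and defines a simplicial $1$-cocycle. The map $f$ is exact if and only if $f^*\lambda_0$ is the differential of a PL function. This is automatic when $H^1(P;\R)=0$.
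\end{remark}

We say that $g_k\to g$ \textbf{in the Lipschitz sense} if the supremum norm and the Lipschitz constant of $g_k-g$ both tend to $0$. Suppose this holds and $g$ is smooth near $a$. If $a_k\neq b_k$ both tend to $a$ and $(a_k-b_k)/|a_k-b_k|\to v$, then
\begin{equation}\label{eq:secant}
\frac{g_k(a_k)-g_k(b_k)}{|a_k-b_k|}\longrightarrow dg_a(v).
\end{equation}
The following proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:approx}
Let $\Omega\subset\R^n$ be open, connected and simply connected. Let $g_t:\Omega\to\C^n$, $t\in[0,1]$, be a smooth family of Lagrangian immersions such that $g_0$ is affine and $g_t=g_0$ on a connected open set $A$. Let $P\subset\Omega$ be a compact polyhedron and let $A_0\subset A$ be compact. Then $g_1|_P$ is a limit, in the Lipschitz sense, of polyhedral isotropic maps that agree with $g_0$ on $P\cap A_0$.
\end{proposition}

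\subsection{Loose conical points}
Consider a proper immersion $g$ of an oriented $n$-manifold in a symplectic $2n$-manifold that is an embedding outside a compact set. Its \textbf{self-intersection index} $I(g)$ is the number of double points of a generic perturbation, counted with signs if $n$ is even and modulo $2$ if $n$ is odd. It is invariant under compactly supported regular homotopy. Loose Legendrians are defined in \cite{Mur}; we use them only through the next two statements.

\begin{theorem}[Eliashberg--Murphy {\cite[Theorem 2.2]{EM}}]\label{thm:EM}
Let $n\geq3$, and let $X$ be a simply connected symplectic $2n$-manifold with a negative Liouville end. Let $g:L\to X$ be a proper Lagrangian immersion of a connected manifold that is an embedding outside a compact set and is cylindrical over a loose Legendrian at the negative end. Suppose that $I(g)=0$ and, if $n=3$, that $X\setminus g(L)$ has infinite Gromov width. Then a compactly supported Hamiltonian regular homotopy connects $g$ to an embedding.
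\end{theorem}

For us $X$ will be an open subset of $\C^n\setminus\{0\}$, and its negative end will be a punctured ball about $0$.

\begin{lemma}\label{lem:cone}
Let $n\geq 3$, $m\in\Z$ and $r>0$, and let $j_0:\R^n\to\C^n$ be a linear isometric Lagrangian embedding. There is a smooth family of Lagrangian immersions $j_u:\R^n\setminus\{0\}\to\C^n\setminus\{0\}$, $u\in[0,1]$, starting at $j_0$, such that:
\begin{enumerate}
\item $|j_u(p)|=|p|$ for all $p$, and $j_u(p)=j_0(p)$ for $|p|\geq r$;
\item near $0$, $j_1(p)=|p|\,\phi(p/|p|)$, where $\phi:S^{n-1}\to S^{2n-1}$ is a loose Legendrian embedding with image in $\{x_n>0\}$;
\item $I(j_1)=m$, modulo $2$ if $n$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_0=j_0|_{S^{n-1}}$. Stabilization gives a Legendrian regular homotopy $\phi_\tau$, $\tau\in[0,1]$, that ends at a loose embedding and whose trace has index $m$; see \cite[Sections 7.4 and 7.7]{CE} and \cite{Mur}. A proper compact subset of $S^{2n-1}$ can be moved into any open set by a contact isotopy. So we may assume that $\phi=\phi_1$ has image in $\{x_n>0\}$.

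Identify $\C^n\setminus\{0\}$ with $\R\times S^{2n-1}$, and $\R^n\setminus\{0\}$ with $\R\times S^{n-1}$, by $(t,a)\mapsto e^{t/2}a$. Then $\lambda_0=e^t\alpha$. Let $R_c$ denote the Reeb flow of $\alpha$ at time $c$. Choose a slowly varying function $\tau(t)\in[0,1]$ that equals $0$ for $e^{t/2}\geq r$ and $1$ for $t\ll0$. We use the usual Lagrangian correction of the trace:
\[
j_u(t,a)=\big(t,\,R_{H(t,a)}\phi_{u\tau(t)}(a)\big),\qquad H(t,a)=\alpha\big(\partial_t\phi_{u\tau(t)}(a)\big).
\]
Then $j_u^*(e^t\alpha)=e^t(dH+H\,dt)=d(e^tH)$. If $\tau$ varies slowly enough, these maps are immersions, and they remain so when $H$ is scaled down to $0$. Hence $I(j_1)$ is the index of the trace.
\end{proof}

\section{Polyhedral Lagrangian immersions}\label{sec:imm}

Let $M$ be a closed, connected PL $n$-manifold with $n\geq2$. In this section we map $M$ to $\C^n$ with isolated double points, and then gather these in one face.

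\subsection{Immersions from colorings}
Fix a triangulation of $M$ that is a barycentric subdivision. Its vertices can be colored by $0,\dots,n$ so that the vertices of each simplex have distinct colors. Such a coloring embeds the cone on $M$ in a product of $n+1$ trees; this observation is classical, see for example \cite{MZ}. We combine it with a symplectic reduction.

\begin{proposition}\label{prop:imm}
There is an exact polyhedral isotropic map $f:M\to\C^n$, affine and injective on each simplex, with the following property. There are only finitely many pairs $a\neq b$ with $f(a)=f(b)$, and each of them lies in the interiors of two $n$-simplices whose images are transverse.
\end{proposition}

\begin{proof}
For each vertex $v$ of color $j$, choose a vector $u_v$ with positive real part in the $j$th coordinate line of $\C^{n+1}$, so that distinct vertices give distinct rays. To each simplex associate the cone spanned by the vectors of its vertices. These cones are isotropic, because distinct coordinate lines are $\omega$-orthogonal. They meet only along common faces, because the $j$th coordinate of a point determines the vertex of color $j$ and its coefficient.

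Choose $\xi\in\C^{n+1}$ close to $(i,\dots,i)$ and outside every proper real subspace spanned by some of the $u_v$. The linear form $\ell=\omega(\cdot,\xi)$ is positive on each $u_v$. Rescale the $u_v$ so that $\ell(u_v)=1$. Then $v\mapsto u_v$ embeds $M$, affinely on simplices, in the hyperplane $\Pi=\{\ell=1\}$. The kernel of $\omega|_\Pi$ is $\R\xi$, so $\Pi/\R\xi$ is an affine symplectic space, which we identify with $\C^n$. Let $\pi:\Pi\to\C^n$ be the projection and put $f=\pi|_M$.

The map $f$ is polyhedral isotropic. The radial Liouville form of $\C^{n+1}$ vanishes on the cones, and on $\Pi$ it differs from $\pi^*\lambda_0$ by an exact form. Hence $f$ is exact.

Suppose $f(a)=f(b)$ with $a\neq b$, $a\in\Int\sigma$ and $b\in\Int\tau$. Then $\xi$ is a multiple of $a-b$, so it lies in the span of the vertices of $\sigma$ and $\tau$. By the choice of $\xi$, this span has dimension $2n+2$. Thus $\sigma$ and $\tau$ are disjoint $n$-simplices, and their vertices form a real basis of $\C^{n+1}$. In this basis the coefficients of $a-b$ at the vertices of $\sigma$ sum to $1$. It follows that $(a,b)$ is determined by $\sigma$, $\tau$ and $\xi$. It also follows that $\xi\notin T\sigma\oplus T\tau$, which gives transversality.
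\end{proof}

\subsection{Moving double points}
We now allow the interiors of the top faces to bend.

\begin{definition}
A map $g:M\to\C^n$ is \textbf{admissible} if the following hold.
\begin{enumerate}
\item On each $n$-simplex, $g$ is connected to $f$ by a smooth family of Lagrangian immersions that agree with $f$ near the boundary.
\item The multiple points of $g$ are finitely many transverse double points, and their preimages lie in the interiors of $n$-simplices.
\end{enumerate}
\end{definition}

If more than two sheets of $f$ pass through a point, we separate them by small generic translations, cut off by Hamiltonians. This produces an admissible map. The next lemma is a Lagrangian version of the classical device of pushing intersections across faces, which goes back to van Kampen \cite{vK}.

\begin{lemma}\label{lem:move}
For any $n$-simplex $\Delta$, there is an admissible map all of whose double points have both preimages in $\Int\Delta$.
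\end{lemma}

\begin{proof}
Let $g$ be admissible and let $g(p)=g(q)$ with $p\neq q$. Let $c$ be an embedded arc from $p$ to a point $p'$ that contains no other preimage of a double point. For two kinds of arcs, we change $g$ on a small closed ball $N$ about $q$ so that the pair $(p,q)$ is replaced by $(p',q)$ and the other double points are unchanged.

In both cases, let $D$ be a thin neighborhood of $c$, disjoint from $N$, such that $g$ is injective on $D$ and on $N$, and $g(D)\cap g(N)=\{g(p)\}$. Choose a neighborhood $O$ of $g(c)$ whose closure is disjoint from $g(M\setminus(D\cup\Int N))$.

\emph{Case 1: $c$ is a smooth arc in the interior of an $n$-simplex.} Take an isotopy of $D$, supported near $c$, that moves $p$ to $p'$. It extends to a Hamiltonian isotopy $\psi_t$ that is supported in $O$ and preserves $g(D)$. Replace $g|_N$ by $\psi_1\circ g|_N$. The new sheet meets $g(D)$ only at $g(p')$, and transversely. It has no other new intersections, since it has changed only inside $O$.

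\emph{Case 2: $c$ is a short segment crossing an $(n-1)$-simplex $\rho$.} Near an interior point of $\rho$ we have $g=f$, and $f$ parametrizes two distinct Lagrangian half-spaces with a common boundary $E$. They give two distinct rays in the plane $E^\omega/E$, and some linear form is positive on one ray and negative on the other. So in suitable affine symplectic coordinates, $f$ parametrizes a piece of $S(\R^n)$, where $\R^n=\{y=0\}$,
\[
S(x,y)=(x,\,y_1+\kappa(x_1),\,y_2,\dots,y_n),
\]
and $\kappa$ is continuous and linear on each half-line. We take $c$ to correspond to a short segment of the $x_1$-axis, with $x_1<0$ at $p$ and $x_1>0$ at $p'$. Take $N$ so small that $g(N)\subset\{x_1<0\}$ and that $S^{-1}g(N)$ meets $\R^n$ in a single point.

Choose a Hamiltonian isotopy $\psi_t$, supported in $S^{-1}(O)$, that preserves $\R^n$ and moves $S^{-1}g(p)$ to $S^{-1}g(p')$. The compact smooth sheet $N'=\psi_1S^{-1}g(N)$ meets $\R^n$ in one transverse point, at which $x_1>0$. Let $S_\epsilon$ be the smooth symplectic shear obtained by smoothing $\kappa$ within $|x_1|<\epsilon$. Replace $g|_N$ by $S_\epsilon\psi_1S^{-1}g|_N$.

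For small $\epsilon$ this changes $g$ only inside $O$ and away from $\partial N$, and the isotopy $\psi_t$ supplies the required family of immersions. The map $S^{-1}S_\epsilon$ is the identity for $|x_1|\geq\epsilon$ and tends uniformly to the identity. Moreover $N'\cap\{|x_1|\leq\epsilon\}$ stays at a positive distance from $\R^n$. Hence the new sheet meets $g(D)$ only at $g(p')$, and transversely.

The complement of the $(n-2)$-skeleton and of a finite set is connected. So finitely many moves of these two kinds carry $p$ into $\Int\Delta$. Repeat this for each preimage of each double point.
\end{proof}

\section{Embeddings in dimension at least three}\label{sec:high}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $f$ be given by Proposition~\ref{prop:imm}, let $\Delta$ be an $n$-simplex, and let $g$ be given by Lemma~\ref{lem:move}. The argument has three steps.
\begin{enumerate}
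\item We introduce a loose conical point in $\Delta$ and use it to remove all the double points.
\item We make the resulting embedding polyhedral away from the conical point.
\item We cut along a hyperplane near that point, and close the hole with a thin wall and a polyhedral cone.
\end{enumerate}

\textit{Step 1:} Choose a point of $\Int\Delta$ near which $g=f$ and which is not a preimage of a double point. Identify $\Delta$ with a simplex in $\R^n$, and translate $\C^n$, so that this point and its image are the origins and $f|_\Delta$ is a linear isometry. Put
\[
L=\Int\Delta\setminus\{0\},\qquad X=\C^n\setminus\big(g(M\setminus\Int\Delta)\cup\{0\}\big).
\]
All the double points belong to $\Delta$, so $g|_L$ is a proper immersion in $X$ and is an embedding outside a compact set. The set removed from $\C^n$ is a finite union of smooth simplices of codimension at least $3$, so $X$ is simply connected. The complement of $g(L)$ in $X$ contains arbitrarily large round balls.

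Apply Lemma~\ref{lem:cone}, with $m=-I(g|_L)$, in a ball about $0$ that meets $g(M)$ only in the flat disk. Then Theorem~\ref{thm:EM} applies. We obtain a continuous injective map $G:M\to\C^n$, with $G(0)=0$, that has the following properties.
\begin{itemize}
\item On each $n$-simplex other than $\Delta$, and on $\Delta\setminus\{0\}$, the map $G$ is connected to $f$ by a smooth family of Lagrangian immersions that agree with $f$ near the boundary of the simplex.
\item For some $r_0>0$, on the ball $B=\{|p|\leq r_0\}\subset\Int\Delta$ we have $G(p)=|p|\phi(p/|p|)$, and $x_n\circ\phi\geq c>0$.
\end{itemize}

\textit{Step 2:} Fix $0<s<cr_0$, and let $Q=\{p\in B:x_n(G(p))\leq s\}$. Then $Q\subset\Int B$. Choose an open cube $O\subset B$ centered at $0$ on which $x_n\circ G<s/2$.

We apply Proposition~\ref{prop:approx} in each $n$-simplex. Take $\Omega$ to be the interior of the simplex, or $L$ in the case of $\Delta$. Note that $L$ is simply connected because $n\geq3$. Take $A$ to be a thin collar of the boundary. Take $P$ to be a slightly smaller simplex with boundary in $A$, with $O$ removed in the case of $\Delta$, and take $A_0$ to be a compact neighborhood of that boundary. Extending by $f$, we obtain polyhedral isotropic maps
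\[
G_k:M\setminus O\to\C^n
\]
that agree with $G$ on a fixed neighborhood of the $(n-1)$-skeleton and converge to $G$ in the Lipschitz sense on each simplex.

For large $k$ the map $G_k$ is injective. Otherwise there are $a_k\neq b_k$ with $G_k(a_k)=G_k(b_k)$. Since $G$ is injective, after passing to a subsequence both points converge to the same point $a$. If $a$ is in the $(n-1)$-skeleton, then $G_k=G$ near $a$, a contradiction. If it is not, then $G$ is an immersion at $a$, which contradicts \eqref{eq:secant}.

\textit{Step 3:} For large $k$, the function $x_n\circ G_k$ increases at rate at least $c/2$ along each ray in $B\setminus O$, from a value below $s$ to a value above $s$. So
\[
\Sigma_k=\{p\in B\setminus O: x_n(G_k(p))=s\}
\]
is a polyhedron that meets each ray from $0$ exactly once. It is a radial graph over $S^{n-1}$, with Lipschitz constant bounded independently of $k$. The region $Q_k$ that it bounds is the cone on $\Sigma_k$ with apex $0$.

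On $\Sigma_k$ write $G_k=(z_k,s,\eta_k)\in\C^{n-1}\times\R_{x_n}\times\R_{y_n}$. Since $x_n$ is constant there, $z_k$ is polyhedral isotropic. Since $\Sigma_k$ is simply connected, Remark~\ref{rem:prim} gives a PL function $h_k$ on $\Sigma_k$ with
\begin{equation}\label{eq:h}
\omega(z_k,dz_k)+s\,dh_k=0.
\end{equation}
Thus $s\,d(\eta_k-h_k)=\omega(G_k,dG_k)$ on $\Sigma_k$. The form $\omega(G,dG)$ vanishes on $B\setminus\{0\}$, because $G$ is a Lagrangian cone there. The $\Sigma_k$ have bounded intrinsic diameter, so Lipschitz convergence shows that the oscillation of $h_k-\eta_k$ tends to $0$. We choose the additive constant in $h_k$ so that $h_k-\eta_k$ is positive and tends uniformly to $0$.

Define the wall and the cone
\begin{align*}
W_k&=\{(z_k(a),s,y): a\in\Sigma_k,\ \eta_k(a)\leq y\leq h_k(a)\},\\
C_k&=\{t\cdot(z_k(a),s,h_k(a)): a\in\Sigma_k,\ 0\leq t\leq1\}.
\end{align*}
Both are polyhedra. Each face of $W_k$ lies in the product of an isotropic plane of $\C^{n-1}$ with a line, so it is isotropic. The faces of $C_k$ are isotropic by \eqref{eq:h}.

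We claim that, for large $k$, the vertical segments that form $W_k$ are pairwise disjoint. If not, there are $a_k\neq b_k$ in $\Sigma_k$ with $z_k(a_k)=z_k(b_k)$ and $\eta_k(a_k)-\eta_k(b_k)\to0$. As before, we may assume that both points converge to the same point $a$. The vectors $G_k(a_k)-G_k(b_k)$ are parallel to $\partial_{y_n}$. So by \eqref{eq:secant}, $\partial_{y_n}$ is tangent to the cone $G(B)$ at $G(a)$. That tangent space is Lagrangian and contains the radial vector $G(a)$. But $\omega(G(a),\partial_{y_n})=s\neq0$, a contradiction.

Therefore $W_k$ is PL homeomorphic to $\Sigma_k\times[0,1]$, and $C_k$ is an embedded cone on one end of it. The other end is $G_k(\Sigma_k)$. So $G_k|_{\Sigma_k}$ extends to a PL homeomorphism $Q_k\to W_k\cup C_k$.

The set $W_k\cup C_k$ lies in $\{x_n\leq s\}$, so it misses $G_k(B\setminus Q_k)$. It also lies in arbitrarily small neighborhoods of $G(Q)$ as $k\to\infty$, so for large $k$ it misses $G_k(M\setminus\Int B)$. We have thus constructed a polyhedral Lagrangian embedding of $M$. It agrees with the exact map $f$ on the $1$-skeleton of the original triangulation, so it is exact.
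\end{proof}

\section{Obstructions to polyhedral Lagrangian surfaces}\label{sec:obs}

In this section we prove Theorem~\ref{thm:obs}. A polyhedral Lagrangian $S^2$ or $\RP^2$ is exact by Remark~\ref{rem:prim}. We first enclose it in a Liouville domain, and then treat the two surfaces separately.

\subsection{Liouville neighborhoods}

\begin{lemma}\label{lem:nbhd}
Let $K\subset\C^2$ be a closed, exact, polyhedral Lagrangian surface. There are a compactly supported smooth function $H$ and a compact domain $W$ with smooth boundary such that $K\subset\Int W$ is a homotopy equivalence and the Liouville vector field of $\lambda_0+dH$ points transversely out of $W$.
\end{lemma}

\begin{proof}
Triangulate $K$, let $F$ be a primitive of $\lambda_0|_K$, and put $d(x)=\dist(x,K)$. For a simplex $\sigma$, let $d_\sigma$ be the distance to its affine span. Let $K_\sigma$ be the cone that agrees with $K$ near an interior point $x_\sigma$ of $\sigma$.

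\textit{Step 1: local models.} Let $E$ be the tangent space of $\sigma$. Decompose $\C^2=E\oplus iE\oplus E'$ orthogonally, and write $x=x_\sigma+q+p+w$ accordingly. The triangles that contain $\sigma$ are tangent to $E^\omega=E\oplus E'$. Hence $K_\sigma=\{p=0,\ w\in C_\sigma\}$ for a cone $C_\sigma\subset E'$.

The vector field $Z_\sigma=p+\frac12w$ is Liouville. If $w'$ is a point of $C_\sigma$ nearest to $w$, then $\langle w',w-w'\rangle=0$. So for any point $k$ of $K_\sigma$ nearest to $x$,
\begin{equation}\label{eq:expand}
\langle Z_\sigma(x),x-k\rangle=|p|^2+\tfrac12|w-w'|^2\geq\tfrac12|x-k|^2.
\end{equation}
Write $\iota_{Z_\sigma}\omega=\lambda_0+dH_\sigma$, where $H_\sigma$ is a polynomial of degree at most $2$. Since $Z_\sigma$ is tangent to the triangles containing $\sigma$, we can normalize $H_\sigma$ to equal $-F$ on them.

Let $\sigma$ be a face of $\tau$. Then $H_\sigma-H_\tau$ vanishes on $K_\tau$. Its gradient vanishes on the affine span of $\sigma$, because $Z_\sigma$ and $Z_\tau$ both do. Integrating along a shortest segment from $K_\tau$ to $x$ gives
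\begin{equation}\label{eq:diff}
|H_\sigma(x)-H_\tau(x)|\leq C\,d_\sigma(x)\dist(x,K_\tau),
\end{equation}
where $C>0$ depends only on $K$.

\textit{Step 2: patching.} Put $\epsilon=1/(8C)$. Choose small radii $r_1\gg r_1'\gg r_2\gg r_2'\gg r_3$, and cutoff functions $\beta_1,\beta_2$ with values in $[0,1]$, such that $\beta_j=1$ on $[0,r_j']$, $\beta_j=0$ on $[r_j,\infty)$, and $|r\beta_j'(r)|\leq\epsilon$. We define $H$ on $\{d<2r_3\}$.

Consider first a point at distance more than $r_1'/2$ from the vertices. It is within $2r_2$ of at most one edge $e$. If it is at distance more than $r_2'/2$ from all the edges, it is within $2r_3$ of exactly one triangle $\tau$. So we may put
\[
H'=\beta_2(d_e)H_e+(1-\beta_2(d_e))H_\tau
\]
within $2r_2$ of $e$, and $H'=H_\tau$ elsewhere. Then put
\[
H=\beta_1(d_v)H_v+(1-\beta_1(d_v))H'
\]
within $2r_1$ of a vertex $v$, and $H=H'$ elsewhere. Extend $H$ from a neighborhood of $\{d\leq r_3\}$ to a compactly supported function.

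Wherever a simplex $\sigma$ contributes to these formulas, the points of $K$ nearest to $x$ are the points of $K_\sigma$ nearest to $x$. The Liouville vector field $Z$ of $\lambda_0+dH$ is a convex combination of the contributing $Z_\sigma$, plus two terms involving the derivatives of the cutoffs. By \eqref{eq:diff}, each of those terms has norm at most $C\epsilon d=d/8$. So \eqref{eq:expand} gives
\[
\langle Z(x),x-k\rangle\geq\tfrac14d(x)^2
\]
whenever $d(x)\leq r_3$ and $k\in K$ is nearest to $x$. If $\varphi_t$ is the flow of $Z$, it follows that
\begin{equation}\label{eq:contract}
d(\varphi_{-t}x)\leq e^{-t/4}d(x)\qquad\text{for } t\geq0 \text{ and } d(x)\leq r_3.
\end{equation}

\textit{Step 3: the domain.} Choose a smooth function $\mu\geq0$ whose zero set is $\{d\leq r_3/2\}$. On $\{d\leq r_3\}$ put $\Psi(x)=\int_0^\infty\mu(\varphi_{-t}x)\,dt$. By \eqref{eq:contract}, $\Psi$ is smooth and has the same zero set as $\mu$. Also $Z\Psi=\mu$. So for small $b>0$, the set $W=\{d\leq r_3,\ \Psi\leq b\}$ is a compact smooth domain out of which $Z$ points transversely.

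The backward flow preserves both $W$ and $K$. For large $T$, it carries $W$ into a regular neighborhood of $K$ contained in $W$. Composing $\varphi_{-T}$ with the retraction of that neighborhood gives a homotopy inverse of the inclusion $K\subset W$.
\end{proof}

Since $H_1(W,\partial W)\cong H^3(W)=0$, the contact manifold $Y=\partial W$ is connected when $K$ is.

\subsection{The sphere}
We use two facts about closed symplectic $4$-manifolds.
\begin{enumerate}
\item[(F1)] Every weak symplectic filling of a closed, connected contact $3$-manifold embeds symplectically in a closed symplectic $4$-manifold \cite{Eli,Etn}, which can be chosen to have $b^+>1$ \cite{KM04}.
\item[(F2)] A closed symplectic $4$-manifold with $b^+>1$ contains no smoothly embedded sphere of self-intersection $0$ whose homology class has infinite order. Indeed, such a sphere forces the Seiberg--Witten invariants to vanish \cite[Lemma 5.1]{FS}, contrary to \cite{Tau94}.
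\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:obs} for $S^2$]
Suppose $K$ is a polyhedral Lagrangian sphere, and let $W$ be given by Lemma~\ref{lem:nbhd}. Let $B\subset\Int W$ be a regular neighborhood of a spanning tree in the $1$-skeleton of $K$. Then $B$ and $B'=S^4\setminus\Int B$ are PL $4$-balls. The disk $D=K\cap B'$ is locally flat, because it contains no vertex of $K$.

A PL homeomorphism $B'\to B$ that is the identity on the boundary carries $D$ to a disk $D'\subset B$. The sphere $D\cup D'$ is locally flat, so it can be smoothed \cite{Wal} to a sphere $S\subset\Int W$. This sphere is homologous to $K$ in $W$, since the two differ only inside a ball. It has self-intersection $0$, since it lies in $\R^4$.

Choose a closed $2$-form $\theta$ on $W$ with $\int_S\theta\neq0$. For small $\delta>0$, the pair $(W,\omega+\delta\theta)$ is a weak filling of $Y$. Embed it in a closed manifold by (F1). There $S$ has non-zero symplectic area, so its class has infinite order. This contradicts (F2).
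\end{proof}

\subsection{The projective plane}
All Floer groups have $\Z/2$ coefficients. For a nondegenerate contact form on a closed, connected $3$-manifold $Y$, let $ECH^L(Y)$ be the part of embedded contact homology generated by orbit sets of action less than $L$. We use the following facts.
\begin{enumerate}
\item[(F3)] There is an isomorphism $ECH(Y)\cong\HM^*(Y)$ with monopole Floer cohomology. It takes the summand of $ECH(Y)$ for each class in $H_1(Y)$ to the summand for a single spin$^c$ structure \cite{Tau10}.
\item[(F4)] Let $V$ be an exact symplectic cobordism with convex end $Y_+$ and concave end $Y_-$, both nondegenerate. Under (F3), the map
\[
\Phi=\sum_{\s}\HM^*(V,\s):\HM^*(Y_+)\to\HM^*(Y_-)
\]
is the direct limit of maps $ECH^L(Y_+)\to ECH^L(Y_-)$ \cite[Theorem 1.9]{HT}.
\item[(F5)] A cobordism from $S^3$ to $S^3$ with $b_1=b_2=0$ induces an isomorphism on $\HM^*(S^3)$ for each spin$^c$ structure. Indeed, it induces an isomorphism of degree $0$ on $\overline{HM}_*(S^3)$ \cite[Proposition 39.1.2]{KM}, and $\HM_*(S^3)$ is the part of that group below a fixed degree.
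\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:obs} for $\RP^2$]
Suppose $K$ is a polyhedral Lagrangian projective plane, and let $H$ and $W$ be given by Lemma~\ref{lem:nbhd}. After a small perturbation of $Y=\partial W$, its contact form is nondegenerate. Let $\mathcal E$ be an irrational ellipsoid whose interior contains $W$ and the support of $H$. Then $V=\mathcal E\setminus\Int W$, with the form $\lambda_0+dH$, is an exact cobordism with convex end $S^3$ and concave end $Y$.

Let $V'=S^4\setminus\Int W$, which is $V$ with a ball attached. Since $W\simeq\RP^2$, Alexander duality shows that $V'$ is a rational homology ball with $H^2(V')\cong H_1(W)=\Z/2$. The Mayer--Vietoris sequence gives
\[
H^1(Y)=0,\qquad H^2(Y)\cong H^2(W)\oplus H^2(V').
\]
So $V$ has two spin$^c$ structures $\s_1$ and $\s_2$, and their restrictions to $Y$ are distinct.

Each map $\HM^*(V,\s_j)$ is injective. To see this, glue $V$ to an oppositely oriented copy of itself along $Y$. The result is a cobordism from $S^3$ to $S^3$ with $b_1=b_2=0$. Since $H^1(Y)=0$, it has exactly one spin$^c$ structure that restricts to $\s_j$ on both halves. By the composition law, the isomorphism of (F5) factors through $\HM^*(V,\s_j)$.

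The empty orbit set defines a non-zero class $[\emptyset]\in ECH(S^3)$, because the differential vanishes for an irrational ellipsoid. Therefore $\Phi[\em\kern0pt\emptyset]$ has non-zero components in the summands of two different spin$^c$ structures on $Y$.

On the other hand, take $L>0$ smaller than the period of every Reeb orbit of $Y$. Then $[\emptyset]$ comes from $ECH^L(S^3)$, and $ECH^L(Y)$ is generated by the empty set. By (F4), $\Phi[\emptyset]$ is a multiple of the class of the empty set in $ECH(Y)$. By (F3), it lies in the summand of a single spin$^c$ structure. This is a contradiction.
\end{proof}

\section{Examples of polyhedral Lagrangian surfaces}\label{sec:ex}

In this section we prove Theorem~\ref{thm:surf}. A product of two segments, one in each factor of $\C\times\C$, is Lagrangian. So every surface in a product of two planar polygonal graphs is a polyhedral Lagrangian. Surfaces in products of graphs are studied in \cite{Kup,KKS}, and the orientable examples below are of that well-known type. For the non-orientable ones we add a M\"obius band. We use coordinates $(z,x,y)\in\C\times\R^2$.

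\begin{lemma}\label{lem:mob}
Let $\gamma\subset\C$ be the boundary of a rectangle. There is an embedded polyhedral Lagrangian M\"obius band in $\{0\leq x\leq1,\ y\geq0\}$ whose boundary is $\gamma\times\{(1,0)\}$ and whose interior lies in $\{x<1\}\cup\{y>0\}$.
\end{lemma}

\begin{proof}
Let $e$ be the chord joining the midpoints $A$ and $B$ of two opposite sides, and let $\alpha_1,\alpha_2$ be the two arcs of $\gamma$ from $B$ to $A$. Let $\beta$ be the closed path $e\,\alpha_1\,e\,\alpha_2$, where $e$ is traversed from $A$ to $B$ both times. It encloses the two halves of the rectangle with opposite orientations, so its signed area is zero.

There is therefore a PL function $h>0$ on the domain of $\beta$ with $dh=-\omega(\beta,d\beta)$. Its values on the two passages along $e$ differ by a non-zero constant, namely twice the area of one half. So $(\beta,1,h)$ is an embedded polygon. The cone $C$ on this polygon, with apex the origin, is an embedded Lagrangian disk, by the equation for $h$.

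Let $R$ be the parallelogram in $e\times\{1\}\times\R$ between the two lifts of $e$. The boundary of $C$ runs along these two lifts in the same direction, so $C\cup R$ is a M\"obius band. Its boundary consists of the lifts of $\alpha_1$ and $\alpha_2$, together with vertical segments over $A$ and $B$. This is a curve going once around the cylinder $\gamma\times\{1\}\times(0,\infty)$. Add the annulus in the closure of that cylinder between this curve and $\gamma\times\{(1,0)\}$. The annulus and $R$ consist of pieces of products of segments, so they are Lagrangian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surf}]
Fix $k\geq2$. Cut a rectangle into $k-1$ rectangles by parallel chords, and let $\Gamma\subset\C$ be the resulting graph. Let $\gamma_1,\dots,\gamma_k$ be the boundaries of the $k$ complementary regions of $\Gamma$ in $\C\cup\{\infty\}$. Each $\gamma_i$ is the boundary of a rectangle. Let $l_1,\dots,l_k$ be segments from the origin of the second factor, in distinct directions. Then
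\[
P_k=\bigcup_{i=1}^k\gamma_i\times l_i
\]
is obtained from $\Gamma$ by attaching an annulus along each $\gamma_i$. So it is an embedded sphere with $k$ holes.

\emph{Orientable surfaces.} Replace the $l_i$ by polygonal arcs that join the origin to a second point and are otherwise disjoint. The same union is then the double of $P_k$, which is the closed orientable surface of genus $k-1$.

\emph{Non-orientable surfaces.} Take a copy of the band of Lemma~\ref{lem:mob} for each $\gamma_i$. Move it by an orientation-preserving isometry of the second factor that sends $(1,0)$ to the free end of $l_i$ and sends the ray $\{x=1,\ y\leq0\}$ along $l_i$. It then meets $\gamma_i\times l_i$ exactly along its boundary. The bands have bounded size, so when the $l_i$ are long enough there are no other intersections. The union of $P_k$ and these $k$ bands is the connected sum of $k$ projective planes.

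As $k\geq2$ is arbitrary, this gives every closed, connected surface except $S^2$ and $\RP^2$.
\end{proof}

\appendix

\section{Polyhedral approximation}\label{app}

In this appendix we prove Proposition~\ref{prop:approx}. We approximate first generating functions, then Hamiltonian diffeomorphisms, and finally Lagrangian immersions.

\begin{lemma}\label{lem:spline}
Let $S:\R^d\to\R$ be smooth, with compactly supported gradient. There are $C^1$ functions $S_h$, $h>0$, quadratic on the cells of a locally finite polyhedral subdivision, such that $\nabla S_h\to\nabla S$ in the Lipschitz sense as $h\to0$. The support of $\nabla S_h$ lies within distance $O(h)$ of that of $\nabla S$.
\end{lemma}

\begin{proof}
Any $d$ of the $d+2$ vectors
\[
e_1,\ \dots,\ e_d,\quad(1,1,\dots,1),\quad(1,2,\dots,d)
\]
are linearly independent. Call these vectors $v_j$, and let $\mathcal B$ be their centered box spline. This is the probability density of $\sum t_jv_j$, where the $t_j$ are independent and uniform on $[-\frac12,\frac12]$. It is compactly supported, of class $C^1$, and piecewise quadratic \cite[Chapter I]{BHR}.

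The Fourier transform of $\mathcal B$ is $\prod_j\frac{\sin(\zeta\cdot v_j/2)}{\zeta\cdot v_j/2}$. It vanishes to order at least $3$ at each non-zero point of $2\pi\Z^d$. So by Poisson summation, every polynomial $T$ of degree at most $2$ satisfies
\[
\sum_{j\in\Z^d}T(j)\,\mathcal B(x-j)=(T*\mathcal B)(x)=T(x)+\text{constant}.
\]
Put $S_h(x)=\sum_jS(hj)\,\mathcal B(x/h-j)$. Comparing $S$ with its second Taylor polynomial at each point gives $\nabla S_h-\nabla S=O(h^2)$, and $D^2S_h-D^2S=O(h)$ almost everywhere. The statement about supports holds because constants are reproduced.
\end{proof}

\begin{lemma}\label{lem:ham}
Let $O\subset\C^n$ be open, and let $\varphi$ be generated by a Hamiltonian with compact support in $O$. Then $\varphi$ is a limit, in the Lipschitz sense, of PL homeomorphisms that are symplectic on each cell and are compactly supported in $O$.
\end{lemma}

\begin{proof}
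Convergence in the Lipschitz sense to smooth maps is preserved by composition. So after subdividing the isotopy, we may assume that $\varphi$ is $C^1$-close to the identity. Then $m=\frac12(\mathrm{id}+\varphi)$ is a diffeomorphism. Since $\varphi$ is symplectic, $\varphi(x)-x=i\nabla S(m(x))$ for a smooth function $S$. The gradient of $S$ is compactly supported in $O$, and its Hessian is small. Equivalently,
\[
\varphi=A^+\circ(A^-)^{-1},\qquad A^\pm=\mathrm{id}\pm\tfrac i2\nabla S.
\]
Define $A_h^\pm$ in the same way from the functions $S_h$ of Lemma~\ref{lem:spline}. For small $h$ they are PL homeomorphisms, because they differ from the identity by contractions. On a cell where $S_h$ has Hessian $Q$, the symmetry of $Q$ gives
\[
(A_h^+)^*\omega=\omega+\tfrac14Q^*\omega=(A_h^-)^*\omega.
\]
So the maps $A_h^+\circ(A_h^-)^{-1}$ have the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
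Call $t$ \emph{good} if the conclusion holds with $g_t$ in place of $g_1$. Then $0$ is good. It is enough to show that each $t_0$ has a neighborhood in which either all parameters are good or none are.

Over a relatively compact neighborhood of $P\cup A_0$, the Weinstein neighborhood theorem extends $g_{t_0}$ to a symplectic immersion $\chi:U\to\C^n$, where $U$ is a neighborhood of the zero section in the cotangent bundle. Give $U$ the affine structure pulled back by $\chi$. For $t$ near $t_0$, we can write $g_t=\chi\circ j_t$ near $P\cup A_0$. Here the $j_t$ are Lagrangian embeddings in $U$ that are independent of $t$ near $A_0$.

The closed form $\omega(\partial_tg_t,dg_t)$ on $\Omega$ has a primitive that vanishes on $A$, because $\Omega$ is simply connected and $A$ is connected. So for $t,t'$ near $t_0$, isotopy extension gives a compactly supported Hamiltonian diffeomorphism $\varphi$ of $U\setminus j_t(A_0)$ with $\varphi\circ j_t=j_{t'}$ on $P$.

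By the fragmentation lemma \cite{Ban}, $\varphi$ is a product of Hamiltonian diffeomorphisms, each generated in an open subset of $U\setminus j_t(A_0)$ on which $\chi$ is injective. Apply Lemma~\ref{lem:ham} to each factor. This gives PL symplectic homeomorphisms $\varphi^k$ of $U$ that fix $j_t(A_0)$ and converge to $\varphi$ in the Lipschitz sense.

Now suppose that $t$ is good, with approximations $g^k\to g_t$ on $P$. For large $k$, local inverses of $\chi$ lift $g^k$ to PL maps $j^k:P\to U$. These converge to $j_t$ in the Lipschitz sense and agree with it on $P\cap A_0$. The maps $\chi\circ\varphi^k\circ j^k$ are polyhedral isotropic, agree with $g_0$ on $P\cap A_0$, and converge to $g_{t'}$ in the Lipschitz sense. So $t'$ is good.
\end{proof}

\end{document}
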